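\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
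\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\title[Restricting Galois deformations to one prime above $p$]{On the restriction of global Galois deformations to one prime above $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F\neq\Q$ be a totally real field and let $v$ be a place of $F$ with $F_v=\Q_p$. We ask whether the deformations of a Hilbert modular Galois representation, with a fixed set of ramified places, fill out the local deformation space at $v$. This is the analogue, for the adjoint representation, of Leopoldt's conjecture with one prime above $p$ omitted. The vanishing of the adjoint Selmer group accounts for two of the three local dimensions. We obtain the third for a density one set of eigenforms of $p$-power level on a definite quaternion algebra, with no hypothesis on $p$ or on the residual representation. Under Taylor--Wiles and local unobstructedness hypotheses, we deduce that the image of every irreducible component of the global deformation space contains a $p$-adic open subset of the local one.
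\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Leopoldt's conjecture says that the $p$-adically completed units of a number field embed in the product of the local units above $p$. One expects more: when dimensions and symmetries allow it, the map should stay injective after some of the primes above $p$ are discarded. Predictions of this kind include Jaulent's conjecture \cite{Jau}, the $\Sigma$-Leopoldt conjecture of Hida and Tilouine \cite{HT}, and the strong Leopoldt conjecture of Calegari and Mazur \cite{CM}. By class field theory, they describe how freely a global $p$-adic character can move at the discarded primes.

There is a corresponding question for $\GL_2$. Let $F$ be a totally real field and let $\rho$ be the $p$-adic Galois representation of a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$ without CM. Let $S$ be a finite set of finite places containing those above $p$ and those at which $\rho$ ramifies. The analogue of Leopoldt's conjecture is the injectivity of
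\[ H^1(G_{F,S},\ad^0\rho(1))\longrightarrow\bigoplus_{u\in S}H^1(G_u,\ad^0\rho(1)). \]
This is known. It follows from the vanishing of the adjoint Bloch--Kato Selmer group, proved in increasing generality by Kisin \cite{Kis}, Allen \cite{All16}, and Newton--Thorne \cite{NT}, among others. The question is whether a place $v\mid p$ can be discarded. By duality, this asks whether
\[ \res_v:H^1(G_{F,S},\ad^0\rho)\longrightarrow H^1(G_v,\ad^0\rho) \]
is surjective, that is, whether every first order deformation of $\rho|_{G_v}$ with fixed determinant is global.

Suppose that $F_v=\Q_p$ and that $\rho|_{G_v}$ is irreducible. The source of $\res_v$ has dimension $2[F:\Q]$ and the target has dimension $3$, so one expects surjectivity as soon as $F\ne\Q$. The vanishing of the Selmer group gives rank at least $2$. It says nothing about the remaining line $H^1_f(G_v,\ad^0\rho)$, along which the local representation stays de~Rham. Patched deformation rings do cover local deformation spaces \cite{CEG,BIP}, but they are built from an infinite sequence of auxiliary sets of primes. We know of no earlier general result in which $S$ is fixed.

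Our first theorem settles the question for almost all forms. The spaces of forms ``of level $p^n$'' are defined in \S\ref{sec:quatsetup}.

\begin{mainthm}\label{thm:A}
Let $F$ be a totally real field with at least two places above $p$, and let $v$ be one of them. Let $D$ be a totally definite quaternion algebra over $F$ that is split at $v$. Fix a weight, a central character and a tame level. Then all but a proportion $O(p^{-n})$ of the eigenforms of level $p^n$ on $D^\times$ have a Galois representation $\rho$ such that $\rho|_{G_v}$ is irreducible and
\[ \operatorname{rank}(\res_v)\ \ge\ 2[F_v:\Q_p]+1. \]
If $F_v=\Q_p$, then for these forms $\res_v$ is surjective and
\[ H^1(G_{F,S},\ad^0\rho(1))\longrightarrow\bigoplus_{u\in S\smallsetminus\{v\}}H^1(G_u,\ad^0\rho(1)) \]
is injective.
\end{mainthm}

When $[F:\Q]$ is even we may take $D$ split at all finite places. The theorem then concerns all Hilbert cusp forms of the given weight, central character and level.

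To state the consequences for deformation spaces, fix a residual representation of $G_{F,S}$ and a lift $\mu$ of its determinant. Let $R$ and $R_v$ be the universal pseudodeformation rings with determinant $\mu$ for $G_{F,S}$ and for $G_v$. We say that an irreducible component $\calC$ of $\Spec R$ is \emph{full at} $v$ if the following hold.
\begin{enumerate}
\item[(i)] The image of $\calC$ is Zariski dense in an irreducible component of $\Spec R_v$.
\item[(ii)] There is a point $\rho$ of $\calC$, defined over a finite extension $E'/\Q_p$, such that $\rho|_{G_v}$ is absolutely irreducible and the following is true. Every continuous $r:G_v\to\GL_2(E')$ with determinant $\mu$, whose trace is uniformly close enough to that of $\rho|_{G_v}$, is isomorphic to the restriction of a point of $\calC$.
\end{enumerate}

\begin{mainthm}\label{thm:B}
Assume that $F\ne\Q$ and $F_v=\Q_p$. Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$ without CM, whose Galois representation is a point of $\Spec R$. If $[F:\Q]$ is odd, assume that $\pi$ is essentially square integrable at a finite place other than $v$. Then this point lies on a unique irreducible component of $\Spec R$, and that component is full at $v$.
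\end{mainthm}

\begin{mainthm}\label{thm:C}
Assume that $F\ne\Q$, $F_v=\Q_p$ and $p>2$. Let $\rhobar:G_{F,S}\to\GL_2(\F)$ be absolutely irreducible and totally odd, and let $\mu$ be any continuous lift of $\det\rhobar$. Assume further:
\begin{enumerate}
\item[(a)] $\rhobar$ arises from a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$.
\item[(b)] $\rhobar(G_{F(\zeta_p)})$ is adequate.
\item[(c)] $H^0(G_u,\ad^0\rhobar(1))=0$ for every $u\mid p$.
\end{enumerate}
Then every irreducible component of the universal deformation space of $\rhobar$ with determinant $\mu$ is full at $v$.
\end{mainthm}

Two things are not proved here. We do not show that $\res_v$ is surjective for any one prescribed form. Also, when $F_v\neq\Q_p$, the bound of Theorem~\ref{thm:A} is one more than what was known, but is less than the largest rank that the dimensions permit.

\subsection*{Strategy}
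We need a family of global representations that is de~Rham at $v$ and is not constant there. To find one, we fix the weight and a principal series type at $v$, and let the level grow at the other places above $p$. The resulting completed homology is free over an Iwasawa algebra. Because that algebra is a domain, each associated prime of the Hecke action accounts for a positive proportion of all eigenforms. If the local Galois representation at $v$ were constant along such a prime, then finitely many principal series representations of $\GL_2(F_v)$ would occur with positive limit multiplicity. The argument of DeGeorge and Wallach \cite{DW} excludes this. So the trace of some element of $G_v$ is a nonconstant function, and differentiating it gives the missing cohomology class.

The comparison of Iwasawa ranks with limit multiplicities is due to Calegari and Emerton \cite{CE}, who used it to bound spaces of cusp forms. The nearest precedent for the last step is Hida's proof that the adjoint $\mathcal L$-invariant is generically nonzero in an ordinary family, which rests on the nonconstancy of $U_p$ \cite{Hid}. To move between types at $v$ we use the method of capture, from \cite{CDP} and \cite{EP}. Theorem~\ref{thm:C} also needs an automorphic point of prescribed local type on every component. This is supplied by a theorem of Allen \cite{All19}, which extends work of B\"ockle \cite{Boc} and is proved by intersection theory in the local deformation ring.

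\subsection*{Outline}
Section~\ref{sec:alg} contains the counting lemma and a lemma on tangent vectors. In \S\ref{sec:def} we treat pseudodeformation rings and recall what we need about automorphic Galois representations. Section~\ref{sec:quat} concerns forms on definite quaternion algebras. The main theorems are proved in \S\ref{sec:main}, which ends with an example.

\section*{Notation and Conventions}

We fix a prime $p$ and an isomorphism $\iota:\Qbar_p\xrightarrow{\sim}\C$. We let $E\subset\Qbar_p$ be a finite extension of $\Q_p$, with ring of integers $\calO$ and residue field $\F$, and we enlarge it when necessary. A \emph{point} of a complete Noetherian semilocal $\calO$-algebra is a continuous $\calO$-algebra homomorphism to a finite extension of $E$ in $\Qbar_p$. We write $E'[\delta]$ for the dual numbers over a field $E'$, and $C(X,E)$ for the space of continuous $E$-valued functions on $X$. The continuous dual of a Banach space $\Theta$ is $\Theta^\vee$.

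Throughout, $F$ is totally real and $S$ is a finite set of finite places containing the set $S_p$ of places above $p$. The group $G_{F,S}$ is the Galois group of the maximal extension of $F$ unramified outside $S$ and infinity, and $G_u$ is the absolute Galois group of $F_u$. We fix $v\in S_p$ and put $d_v=[F_v:\Q_p]$. The cyclotomic character is $\epsilon$, and it has Hodge--Tate weight $-1$. Irreducibility of a $p$-adic representation always means irreducibility over $\Qbar_p$.

\section{Towers and tangent vectors}\label{sec:alg}

\subsection{The main lemma}
Let $K$ be a nontrivial uniform pro-$p$ group. Put $K_n=K^{p^n}$ and $i_n=[K:K_n]$. The ring $\Lambda=\calO[[K]][1/p]$ is a Noetherian domain, so it has a skew field of fractions $Q$. The following is due to Harris \cite{Har}; see also \cite[Theorem~2.1]{BLLS}.

\begin{thm}\label{thm:harris}
If $N$ is a finitely generated $\Lambda$-module, then
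\[ \dim_E N_{K_n}=\big(\dim_Q(Q\otimes_\Lambda N)+O(p^{-n})\big)\,i_n. \]
\end{thm}

\begin{defn}
Let $\T$ be a commutative $\calO$-algebra. A \emph{tower of rank} $r$ for $K$ is a Banach representation $\Theta\cong C(K,E)^r$ of $K$, with an $\calO$-linear action of $\T$ by continuous $K$-equivariant operators. We require that $\T$ act diagonalizably on $\Theta^{K_n}\otimes\Qbar_p$ for every $n$.
\end{defn}

Let $\Theta$ be a tower. For a set $Y$ of homomorphisms $\T\to\Qbar_p$, let $N_n(Y)$ be the total dimension of the corresponding eigenspaces in $\Theta^{K_n}\otimes\Qbar_p$. For a prime $\frakp$ of $\T$ and $t\in\T$, put
\[ U(\frakp,t)=\{x:\T\to\Qbar_p\mid x(\frakp)=0,\ x(t)\ne0\}. \]
Let $\Ass(\Theta)$ be the set of primes of $\T$ of the form $\Ann(m)$ with $m\in\Theta^\vee$.

\begin{lem}\label{lem:main}
Let $\Theta$ be a tower of rank $r$.
\begin{enumerate}
\item The set $\Ass(\Theta)$ is finite. If $m\in\Theta^\vee$ and $tm\neq0$, then some $\frakp\in\Ass(\Theta)$ contains $\Ann(m)$ and does not contain $t$.
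\item If $\frakp\in\Ass(\Theta)$ and $t\notin\frakp$, then $N_n(U(\frakp,t))\ge(1-O(p^{-n}))\,i_n$.
\item If we are given $t_\frakp\notin\frakp$ for each $\frakp\in\Ass(\Theta)$, then
\[ N_n\Big(\bigcup_{\frakp}U(\frakp,t_\frakp)\Big)\ge(r-O(p^{-n}))\,i_n. \]
\end{enumerate}
\end{lem}

\begin{proof}
Put $M=\Theta^\vee\cong\Lambda^r$ and $V=Q\otimes_\Lambda M$. Every element of $V$ has the form $\lambda^{-1}m$ with $0\neq\lambda\in\Lambda$ and $m\in M$. For $t\in\T$ we have $t^2\Theta^{K_n}=t\Theta^{K_n}$, and $\bigcup_n\Theta^{K_n}$ is dense in $\Theta$. So $t$ and $t^2$ have the same kernel on $M$, and hence on $V$.

Write $V=\bigoplus_j V_j$, where the $V_j$ are nonzero $\T$-stable $Q$-subspaces that cannot be decomposed further. By Fitting's lemma, each $t\in\T$ is nilpotent or invertible on $V_j$. By the previous paragraph, it is zero or invertible there. Hence $\frakp_j=\Ann(V_j)$ is prime, and it is the annihilator of every nonzero element of $V_j$. The annihilator of $m=\sum m_j$ is the intersection of the $\frakp_j$ with $m_j\ne0$. Since $V_j\cap M\neq0$, it follows that $\Ass(\Theta)=\{\frakp_j\}$. Choosing $j$ with $tm_j\neq0$ proves part (1).

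For an ideal $I$ of $\T$, the space $\Theta^{K_n}[I]$ is dual to $(M/IM)_{K_n}$. Theorem~\ref{thm:harris} therefore gives
\[ \dim_E\Theta^{K_n}[I]=\Big(\sum_{\frakp_j\supseteq I}\dim_QV_j+O(p^{-n})\Big)\,i_n. \]
Put $r_\frakp=\sum_{\frakp_j=\frakp}\dim_QV_j$, so that $r_\frakp\geq1$ and $\sum_\frakp r_\frakp=r$. Subtracting the formula for $I=\frakp+(t)$ from the one for $I=\frakp$, we find
\[ N_n(U(\frakp,t))\ge(r_\frakp-O(p^{-n}))\,i_n. \]
This proves part (2).

For part (3), multiply each $t_\frakp$ by an element of $\frakp'\smallsetminus\frakp$ for every $\frakp'\in\Ass(\Theta)$ not contained in $\frakp$. This shrinks the sets $U(\frakp,t_\frakp)$ and makes them pairwise disjoint. Now sum the last inequality over $\frakp$.
\end{proof}

\subsection{Tangent vectors}

\begin{lem}\label{lem:tangent}
Let $A$ be a complete Noetherian local $\calO$-algebra with residue field $\F$ that is a domain of characteristic zero. Let $f\in A$ be transcendental over $E$. Then there is a nonzero $s\in A$ with the following property. Every point $x:A\to E'$ with $x(s)\ne0$ lifts to a continuous $\calO$-algebra homomorphism $\tilde x:A\to E'[\delta]$ such that $\tilde x(f)\neq x(f)$.
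\end{lem}

\begin{proof}
The ring $A$ is finite over a subring $A_0=\calO[[y_1,\dots,y_m]]$. The derivations $\partial/\partial y_i$ extend uniquely to the fraction field of $A$. The minimal polynomial of $f$ over the fraction field of $A_0$ has coefficients in $A_0$. If every $\partial/\partial y_i$ killed $f$, then by minimality they would all kill these coefficients, and $f$ would be algebraic over $E$. So one of them, say $\partial$, has $\partial f\ne0$.

Choose $0\ne s_0\in A$ with $s_0\partial A\subset A$, and put $s=s_0\cdot s_0\partial f$. If $x(s)\ne0$, then $x$ extends to $A[1/s_0]$, and we set $\tilde x(b)=x(b)+x(\partial b)\delta$. This homomorphism factors through the finite $\calO$-algebra $A/(\ker x)^2$, so it is continuous.
\end{proof}

\section{Deformation theory}\label{sec:def}

\subsection{Pseudodeformation rings}\label{sec:ps}
Our reference is \cite{Che}. Fix a continuous two dimensional determinant of $G_{F,S}$ over $\F$, and a continuous lift $\mu:G_{F,S}\to\calO^\times$ of its determinant character. Let $R$ be its universal deformation ring with determinant character $\mu$, and let $R_v$ be the same ring for its restriction to $G_v$. Both are complete Noetherian local rings, topologically generated by the values of the universal trace, which we denote by $\tau$. For an absolutely irreducible residual representation, $R$ is Mazur's deformation ring with determinant $\mu$.

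A point $x$ of $R$ determines a semisimple representation $\rho_x$ with trace $x\circ\tau$. Suppose that $\rho_x$ is irreducible and is defined over $E'$. Then continuous lifts $\tilde x:R\to E'[\delta]$ of $x$ correspond to classes $c\in H^1(G_{F,S},\ad^0\rho_x)$, by the rule that $\tilde x\circ\tau$ is the trace of $(1+\delta c)\rho_x$. Moreover, if $E'$ is the residue field of $x$, the completed local ring of $R[1/p]$ at $x$ is the deformation ring of $\rho_x$ with determinant $\mu$ on Artinian $E'$-algebras. The same statements hold for $R_v$. We write $r_v(x)$ for the rank of
\[ \res_v:H^1(G_{F,S},\ad^0\rho_x)\to H^1(G_v,\ad^0\rho_x). \]

\begin{lem}\label{lem:open}
Let $A$ be a quotient of $R$ that is a domain of characteristic zero, and let $x$ denote a point of $A$.
\begin{enumerate}
\item If $\rho_x|_{G_v}$ is irreducible, there is $t\in A$ with $x(t)\neq0$ such that $\rho_y|_{G_v}$ is irreducible at every point $y$ with $y(t)\neq0$.
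\item There is a nonzero $t\in A$, independent of $x$, with the following property. If $x(t)\neq0$ and $\rho_x|_{G_v}$ is irreducible, then there is $s\in A$ with $x(s)\ne0$ such that $r_v(y)\ge r_v(x)$ whenever $y(s)\neq0$ and $\rho_y|_{G_v}$ is irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
For part (1), choose $g_1,\dots,g_4\in G_v$ whose images under $\rho_x$ span the matrix algebra, and take $t=\det(\tau(g_ig_j))$.

For part (2), let $\Omega$ be the module of continuous differentials of $R$ over $\calO$. It is a finite $R$-module. Suppose that $\rho_y|_{G_v}$ is irreducible. The fibre $\Omega_y=\Omega\otimes_{R,y}\Qbar_p$ is dual to $H^1(G_{F,S},\ad^0\rho_y)$. A deformation of $\rho_y|_{G_v}$ is determined by its trace \cite[Th\'eor\`eme~1]{Car}. So $\ker(\res_v)$ is the annihilator of the elements $d\tau(g)$ with $g\in G_v$, and $r_v(y)$ is the dimension of their span in $\Omega_y$. Choose $t\neq0$ such that $\Omega\otimes_RA[1/t]$ is free. On $\Spec A[1/t]$ the dimension of this span is the rank of a matrix, and we obtain $s$ from a minor of size $r_v(x)$ that does not vanish at $x$.
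\end{proof}

The next lemma uses Liu's theorem \cite[Theorem~1.0.2]{Liu}, which we recall. Let $L$ be a finite extension of $\Q_p$ and let $N$ be a lattice in a $p$-adic representation of $G_L$. Suppose that each $N/p^n$ is a quotient of a lattice in a semistable representation, with Hodge--Tate weights in an interval independent of $n$. Then $N[1/p]$ is semistable.

\begin{lem}\label{lem:dR}
Let $A$ be a quotient of $R$, and let $Z$ be a set of points of $A$ whose kernels have zero intersection. Assume that there is a finite extension $L/F_v$ such that the $\rho_y|_{G_L}$, for $y\in Z$, are semistable with Hodge--Tate weights in a fixed interval. Let $x\in Z$ with $\rho_x$ irreducible and defined over $E'$, and let $\tilde x:A\to E'[\delta]$ be a continuous lift of $x$. Then the corresponding deformation $\tilde\rho$ of $\rho_x$ is de~Rham at $v$.
\end{lem}

\begin{proof}
Put $B=\calO[[G_{F,S}]]$. Extend $\tau$ and all representations to $B$ by linearity and continuity. For $y\in Z$, let $J_y\subset B$ be the kernel of $\rho_y$.

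Suppose that $b\in\bigcap_yJ_y$. For each $g\in G_{F,S}$, the element $\tau(bg)$ of $A$ vanishes on $Z$, so it is zero. Thus $\tr\tilde\rho(b)\tilde\rho(g)=0$ for all $g$. The $\tilde\rho(g)$ span $\mathrm M_2(E'[\delta])$ over $E'[\delta]$, so $\tilde\rho(b)=0$.

The image $N=\tilde\rho(B)$ is compact, hence a finite free $\Z_p$-module, and $G_{F,S}$ acts on it by left multiplication. The kernel of $B\to N/p^n$ is open and contains $\bigcap_yJ_y$. By compactness it contains a finite intersection $J=J_{y_1}\cap\dots\cap J_{y_m}$. Now $B/J$ is a lattice in a $\Q_p$-subrepresentation of $\bigoplus_j\rho_{y_j}^{\oplus2}$. By Liu's theorem, $N[1/p]$ is a semistable representation of $G_L$. Finally, the space of $\tilde\rho$ is a quotient of a finite sum of copies of $N[1/p]$.
\end{proof}

\subsection{Automorphic Galois representations}\label{sec:aut}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$, unramified outside $S$. Its Galois representation $\rho_\pi:G_{F,S}\to\GL_2(\Qbar_p)$ is irreducible and totally odd. At each place above $p$ it is potentially semistable, with distinct labelled Hodge--Tate weights determined by the weight of $\pi$. At every finite place $u$, the Frobenius semisimplification of its Weil--Deligne representation corresponds to $\pi_u$ under the suitably normalized local Langlands correspondence. See \cite{Ski} and the references there.

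Each $\pi_u$ is generic, so this Weil--Deligne representation has no nonzero map to its first Tate twist. By local duality and the formulas of \cite[\S3]{BK}, it follows that
\begin{equation}\label{eq:generic}
H^2(G_u,\ad^0\rho_\pi)=0\ \text{ for all finite } u,\qquad H^1_g(G_v,\ad^0\rho_\pi)=H^1_f(G_v,\ad^0\rho_\pi);
\end{equation}
see \cite[\S1]{All16}. The following is \cite[Theorem~B]{NT}.

\begin{thm}\label{thm:NT}
If $\pi$ does not have CM, then $H^1_f(F,\ad^0\rho_\pi)=0$.
\end{thm}

We record its standard consequences.

\begin{prop}\label{prop:selmer}
Assume that $\pi$ does not have CM, and put $V=\ad^0\rho_\pi$. Then $H^1_f(F,V(1))=0$ and $H^2(G_{F,S},V)=0$. The map
\[ H^1(G_{F,S},V)\longrightarrow H^1(G_v,V)/H^1_f(G_v,V) \]
is surjective, and its target has dimension $2d_v$.
\end{prop}

\begin{proof}
The difference $\dim H^1_f(G_u,V)-\dim H^0(G_u,V)$ is $[F_u:\Q_p]$ for $u\mid p$, and is zero at the other finite places. Each complex conjugation fixes a line in $V$. Neither $V$ nor $V(1)$ has global invariants. The Greenberg--Wiles formula then gives $\dim H^1_f(F,V(1))=\dim H^1_f(F,V)=0$. The Poitou--Tate sequence now shows that the displayed map is surjective, and that $H^2(G_{F,S},V)$ embeds in $\bigoplus_{u\in S}H^2(G_u,V)$, which is zero by \eqref{eq:generic}. By the local Euler characteristic formula, the target has dimension $3d_v-d_v$.
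\end{proof}

In particular, if $\pi$ does not have CM and defines a point of $R$, then $R[1/p]$ is regular there. Such a point lies on a unique irreducible component of $\Spec R$.

\begin{defn}
A point $x$ of $R$ is \emph{good} if $\rho_x\cong\rho_\pi$ for a cuspidal $\pi$ without CM, the restriction $\rho_x|_{G_v}$ is irreducible, and $r_v(x)\ge2d_v+1$.
\end{defn}

\begin{prop}\label{prop:full}
Assume that $F_v=\Q_p$. Let $x$ be a good point and put $V=\ad^0\rho_x$.
\begin{enumerate}
\item The map $\res_v$ is surjective, and $H^1(G_{F,S},V(1))$ embeds in $\bigoplus_{u\in S\smallsetminus\{v\}}H^1(G_u,V(1))$.
\item The irreducible component $\calC$ of $\Spec R$ through $x$ is full at $v$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $H^0(G_v,V)=H^2(G_v,V)=0$. So $H^1(G_v,V)$ has dimension $3$, and $\res_v$ is surjective. Suppose that $c\in H^1(G_{F,S},V(1))$ vanishes at every place of $S\smallsetminus\{v\}$. By global reciprocity, its restriction to $G_v$ is orthogonal to the image of $\res_v$, so it is zero. Then $c\in H^1_f(F,V(1))=0$. This proves part (1).

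Let $E'$ be the residue field of $x$. Since $\rho_x$ is odd, it is defined over $E'$. Let $\widehat R$ and $\widehat R_v$ be the completed local rings of $R[1/p]$ and $R_v[1/p]$ at $x$ and its image. Both are power series rings over $E'$, because the groups $H^2$ vanish. By part (1), $\widehat R_v\to\widehat R$ is formally smooth, and in particular injective.

Let $\frakq$ be the minimal prime of $R$ that defines $\calC$. It maps to zero in $\widehat R$. Its preimage in $R_v$ therefore maps to zero in $\widehat R_v$, and so is a minimal prime of $R_v$. This gives condition (i).

The rigid analytic generic fibres of $R$ and $R_v$ have the same completed local rings as $R[1/p]$ and $R_v[1/p]$ \cite[Lemma~7.1.9]{dJ}. Hence the map between them is smooth at $x$, and it is open on $E'$-points near $x$ by the implicit function theorem. Points near $x$ lie on $\calC$. Local representations near $\rho_x|_{G_v}$ are irreducible, so they are determined by their traces. This gives condition (ii).
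\end{proof}

\section{Forms on definite quaternion algebras}\label{sec:quat}

\subsection{Setup}\label{sec:quatsetup}
From now on we assume that $S_p\ne\{v\}$. Let $D$ be a totally definite quaternion algebra over $F$ that is split at $v$ and at the finite places outside $S$. Let $G=D^\times/F^\times$, viewed as an algebraic group over $F$, and write $\A_f$ for the finite adeles of $F$. We assume that $E$ contains the image of every embedding of $F$ and splits $D$.

Fix a continuous character $\psi:F^\times\backslash\A_f^\times\to\calO^\times$ that agrees with $\mathrm{Nm}_{F/\Q}^a$ on an open subgroup of $(F\otimes\Q_p)^\times$, for some $a\in\Z$. Fix a compact open subgroup $U^p=\prod_{u\nmid p}U_u$ of $(D\otimes\A_f^p)^\times$, maximal outside $S$, such that $\psi$ is trivial on $U^p\cap\A_f^\times$. For each $u\mid p$, fix an open uniform subgroup $K_u$ of the group of elements of $D_u^\times$ of reduced norm one. It is torsion free, so it maps isomorphically onto an open subgroup of $G(F_u)$. For $\Sigma\subset S_p$ put $K_\Sigma=\prod_{u\in\Sigma}K_u$. We abbreviate $K=K_{S_p}$ and $K^v=K_{S_p\smallsetminus\{v\}}$.

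We will use the following observation several times.
\begin{equation}\label{eq:free}
\parbox{0.85\textwidth}{If $\Sigma\neq\emptyset$ and $U^\Sigma$ is a compact open subgroup away from $\Sigma$, then the image of $U^\Sigma K_\Sigma$ in $G(\A_f)$ acts freely on $G(F)\backslash G(\A_f)$, with finitely many orbits.}
\end{equation}
Indeed, $G(F)$ is discrete and cocompact in $G(\A_f)$. So a stabilizer is finite, and it embeds in the torsion free group $K_\Sigma$.

Let $\Pi$ be the Banach space of continuous functions $D^\times\backslash(D\otimes\A_f)^\times/U^p\to E$ with central character $\psi$. The group $(D\otimes\Q_p)^\times$ acts on it by right translation. By \eqref{eq:free}, we have $\Pi\cong C(K,E)^h$ as a representation of $K$, for some $h$.

A \emph{weight} is an irreducible algebraic $E$-representation $W=W_v\otimes W^v$ of $(D\otimes\Q_p)^\times$ with central character $\mathrm{Nm}_{F/\Q}^a$. The space of \emph{forms of weight $W$ and level $p^n$} is $\Hom_{K_n}(W,\Pi)$. There is a Hecke equivariant decomposition
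\[ \Hom_{K_n}(W,\Pi)\otimes_{E,\iota}\C\cong\bigoplus_\pi(\pi^\infty)^{U^pK_n}, \]
where $\pi$ runs over the automorphic representations of $(D\otimes\A_F)^\times$ whose archimedean component and central character correspond to $W$ and $\psi$; see \cite[\S3.2]{Eme}. The proportions in Theorem~\ref{thm:A} are taken in a basis of eigenforms of this space. If $\pi$ is infinite dimensional, we identify it with its cuspidal Jacquet--Langlands transfer, which has a Galois representation $\rho_\pi$. If $\pi$ is one dimensional, its Galois representation has the form $\rho_\pi=\chi\oplus\chi\epsilon^{-1}$. In both cases $\det\rho_\pi$ is a character $\mu$ that depends only on $\psi$, and $\tr\rho_\pi(\mathrm{Frob}_u)$ is the eigenvalue of the Hecke operator $T_u$ for $u\notin S$.

The $K$-equivariant endomorphisms of the unit ball of $\Pi$ form a profinite ring, isomorphic to $\mathrm M_h(\calO[[K]])$. Let $\T$ be the closed $\calO$-subalgebra generated by the $T_u$ with $u\notin S$. It commutes with $(D\otimes\Q_p)^\times$. It has an open topologically nilpotent ideal, so it is a finite product of local rings, and we enlarge $E$ so that they all have residue field $\F$.

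For every weight $W$, the space $\Hom_E(W,\Pi)$ with its diagonal action is a tower for $K$, of rank $h\dim W$. Its $K_n$-invariants are the forms of level $p^n$. As a $\T$-module it is a sum of copies of $\Pi$, so its set of associated primes does not depend on $W$. We denote this set by $\Ass(\Pi)$.

By density, $\T$ is the inverse limit of the Hecke algebras of weight $W$ and level $p^n$. By the Chebotarev density theorem, the traces of the $\rho_\pi$ glue to a continuous determinant of $G_{F,S}$ over $\T$. So each local factor of $\T$ is a quotient of a ring $R$ as in \S\ref{sec:ps}. We call a point of $\T$ \emph{automorphic} if it comes from some $\pi$ as above, of any weight.

\subsection{Limit multiplicities}
The following is the argument of DeGeorge and Wallach \cite{DW}, carried out at a finite place.

\begin{lem}\label{lem:limit}
Let $\Sigma\subset S_p$ be nonempty, and let $u\notin\Sigma$ be a finite place at which $D$ splits. Fix a weight and a compact open subgroup $U$ away from $\Sigma\cup\{u\}$. Let $\xi$ be an irreducible smooth representation of $\GL_2(F_u)$ that is not essentially square integrable. Put
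\[ m_n=\sum_{\pi_u\cong\xi}\dim(\pi^{\infty,u})^{UK_{\Sigma,n}}, \]
where $\pi$ has the given weight and central character. Then $m_n=o([K_\Sigma:K_{\Sigma,n}])$.
\end{lem}

\begin{proof}
After twisting, we may assume that the central character is unitary. We may also assume that $\xi$ is unitary, since otherwise $m_n=0$. Put $H=G(F_\infty)\times G(F_u)$ and
\[ X_n=G(F)\backslash G(\A_F)/UK_{\Sigma,n}. \]
A fixed Haar measure on $H$ induces a measure on $X_n$, and $\vol(X_n)$ is proportional to $[K_\Sigma:K_{\Sigma,n}]$ by \eqref{eq:free}. Let $L^2_n$ be the space of square integrable automorphic functions of level $UK_{\Sigma,n}$ with the given central character. Then $m_n$ is the multiplicity of $\Xi=\pi_\infty\otimes\xi$ in $L^2_n$.

Let $B\subset H$ be compact. We claim that for large $n$ the map $B\to X_n$, $b\mapsto xb$, is injective for every $x\in X_n$. Choose a compact set $\Omega\subset G(\A_F)$ with $G(F)\Omega=G(\A_F)$. A failure of injectivity gives $1\neq\gamma\in G(F)$ and $g\in\Omega$ with $g^{-1}\gamma g\in BB^{-1}UK_{\Sigma,n}$. Since $G(F)$ is discrete, such $\gamma$ lie in a finite set that is independent of $n$. For each of them, the components at $\Sigma$ of the elements $g^{-1}\gamma g$, for $g\in\Omega$, form a compact set that does not contain $1$. This set misses $K_{\Sigma,n}$ for large $n$, which proves the claim.

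Choose a unit vector $e$ of $\Xi$. Let $\Phi(b)$ be $\overline{\langle be,e\rangle}$ on the preimage of $B$, and zero elsewhere. By the claim, for large $n$ the square of the Hilbert--Schmidt norm of $\Phi$ acting on $L^2_n$ is $\vol(X_n)\|\Phi\|_2^2$. It is also at least
\[ m_n\,|\langle\Xi(\Phi)e,e\rangle|^2=m_n\|\Phi\|_2^4. \]
Hence $\limsup_n m_n/\vol(X_n)\le\|\Phi\|_2^{-2}$. As $\xi$ is not square integrable modulo the centre, $\|\Phi\|_2$ tends to infinity when $B$ exhausts $H$.
\end{proof}

\begin{lem}\label{lem:nonCM}
There is $t_0\in\T$, lying in no prime of $\Ass(\Pi)$, that vanishes at every automorphic point that is one dimensional or has CM.
\end{lem}

\begin{proof}
Let $u\notin S$, let $0\ne P\in\calO[X]$, and let $\frakp\in\Ass(\Pi)$. We first show that $P(T_u)\notin\frakp$. If not, every $\pi$ that contributes to $U(\frakp,1)$ has $\pi_u$ in a fixed finite set of unramified representations. None of these is essentially square integrable. So Lemma~\ref{lem:limit}, with $\Sigma=S_p$, contradicts Lemma~\ref{lem:main}(2).

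The group $G_{F,S}$ has finitely many quadratic characters. For each nontrivial one $\eta$, choose $u(\eta)\notin S$ with $\eta(\mathrm{Frob}_{u(\eta)})=-1$. If $\pi$ has CM, then $\rho_\pi\cong\rho_\pi\otimes\eta$ for one such $\eta$, and $T_{u(\eta)}$ vanishes at $\pi$. There are also only finitely many characters $\chi$ of $G_{F,S}$ with $\chi^2\epsilon^{-1}=\mu$. So a single element $P(T_u)$ as above vanishes at all one dimensional $\pi$. Take $t_0=P(T_u)\prod_\eta T_{u(\eta)}$.
\end{proof}

\subsection{Fixing a type at $v$}
Put $H_v=\GL_2(\calO_{F_v})$. The character $\psi\,\mathrm{Nm}^{-a}$ of $\calO_{F_v}^\times$ has finite order. We choose two inertial classes of irreducible smooth representations of $\GL_2(F_v)$ whose central characters restrict to it. The first is supercuspidal. The second consists of principal series induced from pairs of characters with ramified ratio; all of these induced representations are irreducible. By \cite{Hen}, there are smooth irreducible representations $\sigma_{\mathrm{sc}}$ and $\sigma_{\mathrm{ps}}$ of $H_v$ that occur in exactly the members of the first and of the second class, respectively. We assume that both are defined over $E$.

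Let $\sigma$ be one of them, and let $W=W_v\otimes W^v$ be a weight. Then $\sigma\otimes W_v$ has central character $\psi|_{\calO_{F_v}^\times}$. By \eqref{eq:free}, the space
\[ \Theta(\sigma,W)=\Hom_{H_v}(\sigma\otimes W_v\otimes W^v,\Pi) \]
is a tower for $K^v$. Its $K^v_n$-invariants, tensored with $\C$, are
\[ \bigoplus_\pi\Hom_{H_v}(\sigma,\pi_v)\otimes(\pi^{\infty,v})^{U^pK^v_n}, \]
where $\pi$ has weight $W$. The density statement in the next proof is an instance of capture \cite{CDP,EP}.

\begin{lem}\label{lem:capture}
Let $\frakp\in\Ass(\Pi)$, let $t\in\T\smallsetminus\frakp$, and let $\sigma\in\{\sigma_{\mathrm{sc}},\sigma_{\mathrm{ps}}\}$. There are a weight $W$ and a prime $\frakp'\in\Ass(\Theta(\sigma,W))$ such that $\frakp\subset\frakp'$ and $t\notin\frakp'$.
\end{lem}

\begin{proof}
Let $C(H_v,\psi)$ be the space of continuous $E$-valued functions on $H_v$ with central character $\psi$. Let $\mathcal A$ be the span of the matrix coefficients of the $\sigma\otimes W_v$, as $W_v$ varies. The coefficients of the $W_v$ span the space of algebraic functions with central character $\mathrm{Nm}^a$. So $\mathcal A$ is a module over the algebra of algebraic functions that are invariant under the centre. That algebra separates the points of $H_v/\calO_{F_v}^\times$, so it is dense in $C(H_v/\calO_{F_v}^\times,E)$ by the nonarchimedean Stone--Weierstrass theorem. The elements of $\mathcal A$ have no common zero. Partitioning $H_v/\calO_{F_v}^\times$ into open sets on each of which some element of $\mathcal A$ has no zero, we conclude that $\mathcal A$ is dense in $C(H_v,\psi)$.

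By \eqref{eq:free}, the $H_v$-representation $\Pi$ is the space of continuous maps to $C(H_v,\psi)$ from a finite union of copies of $K^v$. Hence the images of the $H_v$-equivariant maps $\sigma\otimes W_v\to\Pi$ span a dense subspace of $\Pi$.

Write $\frakp=\Ann(m)$ with $m\in\Pi^\vee$. Then $tm\ne0$, so $tm$ is nonzero on one of these images. Complete the corresponding $W_v$ to a weight $W$. For a suitable $e\in\sigma\otimes W$, the functional $m'(\varphi)=m(\varphi(e))$ on $\Theta(\sigma,W)$ satisfies $tm'\ne0$ and $\frakp m'=0$. Now apply Lemma~\ref{lem:main}(1).
\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{Good points are generic}

\begin{prop}\label{prop:generic}
For each $\frakp\in\Ass(\Pi)$ there is $t_\frakp\in\T\smallsetminus\frakp$ such that every automorphic point in $U(\frakp,t_\frakp)$ is good.
\end{prop}

\begin{proof}
Put $A=\T/\frakp$. It is a domain of characteristic zero and a quotient of a ring $R$ as in \S\ref{sec:ps}.

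\emph{Step 1: choice of an open set.} Apply Lemma~\ref{lem:capture} with $\sigma=\sigma_{\mathrm{sc}}$ and $t=1$, and then Lemma~\ref{lem:main}(2). We obtain an automorphic point of $A$ with $\pi_v$ supercuspidal. Its Galois representation is irreducible on $G_v$, because its Weil--Deligne representation is. By Lemma~\ref{lem:open}(1), there is $t_1\in\T\smallsetminus\frakp$ such that $\rho_y|_{G_v}$ is irreducible for all points $y\in U(\frakp,t_1)$. Let $t_0$ be as in Lemma~\ref{lem:nonCM}, and let $t_2\in\T$ lift the element given by Lemma~\ref{lem:open}(2). Put $t=t_0t_1t_2$, so that $t\notin\frakp$.

By Lemma~\ref{lem:open}(2), it is now enough to find one point $x\in U(\frakp,t)$ with $r_v(x)\ge2d_v+1$.

\emph{Step 2: a de~Rham family that moves at $v$.} Apply Lemma~\ref{lem:capture} with $\sigma=\sigma_{\mathrm{ps}}$ and this $t$. It gives a tower $\Theta=\Theta(\sigma_{\mathrm{ps}},W)$ for $K^v$, and a prime $\frakp'\in\Ass(\Theta)$ that contains $\frakp$ but not $t$. Put $A'=\T/\frakp'$. Let $Z$ be the set of points of $U(\frakp',t)$ that occur in some $\Theta^{K^v_n}\otimes\Qbar_p$. By Lemma~\ref{lem:main}(2),
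\begin{equation}\label{eq:mass}
N_n(Z)\ge(1-O(p^{-n}))\,[K^v:K^v_n].
\end{equation}
The same lemma applies to $tb$ for any $b\notin\frakp'$, so no nonzero element of $A'$ vanishes on $Z$. Every point of $Z$ is cuspidal without CM, by the choice of $t_0$.

We claim that $\tau(g)\in A'$ is transcendental over $E$ for some $g\in G_v$. Suppose not. Then these traces generate a field inside $A'[1/p]$. This field is finite over $E$, since it embeds in the residue field of any point of $Z$. It therefore has finitely many $E$-embeddings in $\Qbar_p$, and the representations $\rho_y|_{G_v}$, for $y\in Z$, have only finitely many semisimplifications.

By local-global compatibility, the semisimplification determines the supercuspidal support of $\pi_v$. In our inertial class, the supercuspidal support determines $\pi_v$. Thus only finitely many $\pi_v$ occur in $Z$, and all of them are principal series. Lemma~\ref{lem:limit}, with $u=v$ and $\Sigma=S_p\smallsetminus\{v\}$, gives $N_n(Z)=o([K^v:K^v_n])$. This contradicts \eqref{eq:mass} and proves the claim.

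\emph{Step 3: the extra class.} Apply Lemma~\ref{lem:tangent} to $f=\tau(g)\in A'$, and choose $x\in Z$ at which the resulting element $s$ does not vanish. We obtain a lift $\tilde x:A'\to E'[\delta]$ that changes the trace of $g$. The corresponding class $c\in H^1(G_{F,S},\ad^0\rho_x)$ therefore has $\res_v(c)\ne0$.

The representations $\rho_y|_{G_v}$, for $y\in Z$, all have the same inertial type and the same Hodge--Tate weights. So they become semistable over a single finite extension of $F_v$. By Lemma~\ref{lem:dR}, the deformation $(1+\delta c)\rho_x$ is de~Rham at $v$. This means that $\res_v(c)$ lies in $H^1_g(G_v,\ad^0\rho_x)$, which equals $H^1_f(G_v,\ad^0\rho_x)$ by \eqref{eq:generic}.

We have shown that the image of $\res_v$ meets $H^1_f$ nontrivially. By Proposition~\ref{prop:selmer}, it also maps onto the $2d_v$-dimensional space $H^1/H^1_f$. Hence $r_v(x)\ge2d_v+1$.
\end{proof}

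\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Lemma~\ref{lem:main}(3) to the tower $\Hom_E(W,\Pi)$, with the elements $t_\frakp$ of Proposition~\ref{prop:generic}. It shows that all but a proportion $O(p^{-n})$ of the eigenforms of level $p^n$ give good points. The assertions for $F_v=\Q_p$ follow from Proposition~\ref{prop:full}(1).
\end{proof}

\subsection{Irreducible components}
We now assume that $F\neq\Q$ and $F_v=\Q_p$. There is then a place $w\ne v$ above $p$.

\begin{prop}\label{prop:comp}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$ that defines a point of $R$, and assume that this point lies on only one irreducible component $\calC$ of $\Spec R$. If $[F:\Q]$ is odd, assume that $\pi$ is essentially square integrable at a finite place $u\neq v$. Then $\calC$ contains a good point.
\end{prop}

\begin{proof}
Let $D$ be ramified at the infinite places, and also at $u$ if $[F:\Q]$ is odd. In the latter case $u\in S$. Then $\pi$ transfers to $D^\times$. After enlarging $E$, we can choose $\psi$ and $U^p$ so that $\pi$ defines a point $x$ of $\T$.

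Since $\T$ acts faithfully on $\Pi^\vee$, Lemma~\ref{lem:main}(1) shows that the finitely many primes of $\Ass(\Pi)$ have zero intersection. So $\ker x$ contains one of them, say $\frakp$. The image of $\Spec\T/\frakp$ in $\Spec R$ is irreducible and contains $x$, so it lies in $\calC$. By Lemma~\ref{lem:main}(2), the set $U(\frakp,t_\frakp)$ contains an automorphic point. That point is good by Proposition~\ref{prop:generic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The component is unique by the remark after Proposition~\ref{prop:selmer}. It is full at $v$ by Propositions~\ref{prop:comp} and~\ref{prop:full}(2).
\end{proof}

For Theorem~\ref{thm:C} we use the following result of Allen \cite[Theorems~6.1.6 and~6.3.1]{All19}.

\begin{thm}\label{thm:allen}
Let $p>2$, let $\rhobar$ satisfy the hypotheses of Theorem~\ref{thm:C}, and assume that $\mu$ is de~Rham. For each $u\mid p$, let $r_u$ be a potentially diagonalizable lift of $\rhobar|_{G_u}$ of regular weight and determinant $\mu$, defined over $\calO$. Then every irreducible component of $\Spec R$ contains the Galois representation of a regular algebraic cuspidal automorphic representation that has the inertial type of $r_u$ at each $u\mid p$. The ring $R[1/p]$ is regular at this point.
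\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $p>2$, any two lifts of $\det\rhobar$ differ by the square of a residually trivial character. Twisting by that character identifies the rings $R$ and $R_v$ for the two determinants, compatibly with restriction. So we may assume that $\mu\epsilon$ has finite order. By Proposition~\ref{prop:full}(2), it suffices to find a good point on each component, and for this we may enlarge $E$.

Let $u\mid p$. Since $p>2$, \cite[Theorem~1.6]{BIP} shows that the potentially crystalline lifts of supercuspidal type, with any fixed regular Hodge--Tate weights, are Zariski dense in the generic fibre of the lifting ring of $\rhobar|_{G_u}$. In particular there is such a lift $r_u$ whose labelled weights are all $\{0,1\}$. The character $\mu(\det r_u)^{-1}$ is finitely ramified and residually trivial. Twisting by its square root, we may assume that $\det r_u=\mu|_{G_u}$. The lift $r_u$ is potentially Barsotti--Tate, so it is potentially diagonalizable by \cite[Lemma~4.4.1]{GK}.

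Let $\calC$ be an irreducible component of $\Spec R$. Theorem~\ref{thm:allen} gives a cuspidal $\pi$ whose point lies on $\calC$ and on no other component, and such that $\pi_w$ is supercuspidal. Proposition~\ref{prop:comp} now gives a good point on $\calC$.
\end{proof}

\subsection{An example}
Let $\rho$ be the $p$-adic representation attached to Ramanujan's form $\Delta$, for any prime $p$. Over $\Q$, with $S=\{p\}$, Proposition~\ref{prop:selmer} and the global Euler characteristic formula show that $H^1(G_{\Q,S},\ad^0\rho)$ has dimension $2$. So $\res_p$ is not surjective. The same count shows that $\res_v$ has rank exactly $2d_v$ whenever $v$ is the only place of $F$ above $p$. The hypothesis of a second place in Theorem~\ref{thm:A} is therefore necessary.

Now let $F$ be any real quadratic field in which $p$ splits, with quadratic character $\eta$, and take $S=S_p$. Theorem~\ref{thm:B} applies to the base change of $\Delta$. It produces a three dimensional $p$-adic ball of representations of $G_{\Q_p}$, each of which extends to a representation of $G_F$ that is unramified outside $p$ and infinity and lies on the component through $\rho|_{G_F}$.

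At the point $\rho|_{G_F}$ itself, the image of $\res_v$ is the sum of the images of the classes over $\Q$ with coefficients in $\ad^0\rho$ and in $\ad^0\rho\otimes\eta$. Our counting argument says nothing about any single form, and we do not know whether this sum is the whole local cohomology group for every $p$ and $F$.

\end{document}
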